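\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\vc}{\circledast}
\newcommand{\cc}{\boxtimes}

\title{Finitely Many Phase Transitions for Optimal Decoding of Low Density Parity Check Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a low density parity check (LDPC) code be used on the binary-input Gaussian channel and decoded by the maximum a posteriori (MAP) rule. Kudekar and Macris conjectured that there are only finitely many thresholds, and that correlations between codebits decay at every other noise level. We prove this for generic irregular ensembles, and for all regular ensembles with degrees at least three. If the MAP threshold is set by the stability condition, we do not exclude accumulation at that one point. Between thresholds the limiting conditional entropy is real-analytic and the limiting correlations decay exponentially. At a threshold, other than the stability point, the first derivative of the entropy jumps or the second is unbounded. The main tool is an exact reduction of density evolution, near any optimal fixed point, to finitely many analytic equations.
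\end{abstract}

\section{Introduction and Main Results}

On the binary erasure channel (BEC) the optimal performance of an LDPC ensemble is governed by one polynomial equation. The MAP performance curve consists of finitely many algebraic arcs, joined according to Maxwell's rule \cite{MMU}. On other channels the unknown of density evolution is a probability distribution. Numerical work suggests the same picture, sometimes with several jumps \cite{MMRU}, but the regularity of the set of fixed points is a recognised difficulty \cite{RaU}. Even an exact variational formula for the entropy leaves room for infinitely many jumps, or for a curve that is nowhere analytic.

Montanari \cite{Mo} and Kudekar and Macris \cite{KM} bounded the conditional entropy from below by the replica formula. Giurgiu, Macris and Urbanke \cite{GMU} identified the MAP threshold of a class of ensembles through spatial coupling. Exact formulas for related models with soft constraints appear in \cite{CKPZ,CHL}. In \cite{KM} the second derivative of the entropy is expressed through codebit correlations. Those authors expected the correlations to decay, and the overlaps to concentrate, outside a finite set of noise values. They later proved exponential decay for LDPC codes at sufficiently low noise, by a cluster expansion \cite{KM2}.

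Here we treat the whole noise range of the Gaussian channel (BIAWGNC), with no small parameter and no assumption on the shape of the curve of fixed points. There are two new ingredients. First, at a fixed point which maximizes the replica functional, linearized density evolution is a strict contraction plus a compact operator. This makes the problem locally finite dimensional. Second, a bound on the second derivative of the entropy forces a spectral gap for this operator.

\subsection{Analyticity of the conditional entropy}

Consider the standard ensemble LDPC$(n,\Lambda,P)$, with node degree distributions $\Lambda$ for variables and $P$ for checks. All degrees lie in $\{2,\dots,D\}$. Sockets are matched uniformly and multiple edges are reduced modulo two. Put
\[
\lambda=\Lambda'/\Lambda'(1),\qquad \rho=P'/P'(1),\qquad \alpha=\Lambda'(1)/P'(1).
\]
We identify a binary memoryless symmetric (BMS) channel with the law $c$ of its log-likelihood ratio $l$. The set of these ``densities'' is $\X$. The useless and perfect channels are $\Delta_0$ and $\Delta_\infty$. The BIAWGNC with noise variance $1/s$ is $c_s=N(2s,4s)$. Entropies are in nats, and $h_n(c)$ is the ensemble average of $\frac1n H(\underline X|\underline Y)$.

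Let $\vc$ and $\cc$ be the variable and check node convolutions. The polynomials $\Lambda,\lambda$ act on densities through $\vc$, and $P,\rho$ act through $\cc$. Write $H(x)$ for the entropy and $B(x)$ for the Bhattacharyya parameter of $x$. With $y=\rho(x)$, density evolution and the replica symmetric functional are
\begin{align}
F_c(x)&=c\vc\lambda(y),\nonumber\\
\Phi(c,x)&=H(c\vc\Lambda(y))+\Lambda'(1)\bigl[H(x\cc y)-H(y)\bigr]-\alpha H(P(x)).\label{Phi}
\end{align}
Our starting point is the replica formula.

\begin{proposition}\label{replica}
For every BMS channel, $\lim_n h_n(c)=h(c):=\max_{x\in\X}\Phi(c,x)$.
\end{proposition}

Its proof adapts known methods \cite{Mo,KM,Mo2,Sa,ASS,CKPZ,CHL}. We include it because we need the remainder term later. Let $\M(c)$ be the set of maximizers. When $c=c_s$ we write $h_n(s)$, $h(s)$, $F_s$, $\Phi(s,x)$ and $\M(s)$.

\medskip
\noindent{\bf Definition S.} {\it Let $f(a)=1-\lambda(1-\rho(a))$. The ensemble satisfies $S$ if $f'(a)\neq1$ at every solution $a\in[0,1]$ of $f(a)=a$.}
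\medskip

This condition concerns one explicit polynomial and does not involve the channel. By Sard's theorem it holds for almost all $(\Lambda,P)$ when $D\ge3$. It holds for every regular ensemble with both degrees at least three. Indeed $f'(0)=f'(1)=0$ for these, and the Moore--Shannon inequality $a(1-a)f'>f(1-f)$ \cite{MS} gives $f'>1$ at an interior solution.

If $\lambda'(0)\rho'(1)>1$, let $s_*=2\ln(\lambda'(0)\rho'(1))$ be the stability threshold. We call the ensemble \emph{stability limited} if moreover $h(s_*)=0$. This requires variable nodes of degree two.

\begin{theorem}[Finitely many phase transitions]\label{main}
Let an ensemble satisfying $S$ be used on the BIAWGNC. There is a set $\Theta\subset(0,\infty)$ with the following properties.
\begin{enumerate}
\item[(a)] If the ensemble is not stability limited, $\Theta$ is finite. Otherwise $s_*\in\Theta$, and $\Theta$ has finitely many points outside any neighbourhood of $s_*$.
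\item[(b)] Outside $\Theta$ the maximizer $x_s$ is unique. The entropy $h(s)$, the density $x_s$ (in total variation norm) and the limiting MAP bit error probability are real-analytic there.
\item[(c)] Outside $\Theta$, either $x_s=\Delta_\infty$, or the derivative of $F_s$ at $x_s$ has spectral radius less than one on signed densities of mass zero.
\item[(d)] At a point of $\Theta\setminus\{s_*\}$, either $h'$ jumps or $h''$ is unbounded nearby.
\end{enumerate}
\end{theorem}

Thus the MAP GEXIT curve is made of analytic arcs of stable fixed points, as on the BEC. Part (d) excludes transitions of order higher than two, except possibly at $s_*$.

The reduction applies to other channels. Call a family $(c_\theta)$, indexed by an open interval, \emph{smooth} if each $c_\theta$ is given by a strictly positive, bounded, continuous probability density on $\R$, and $\theta\mapsto c_\theta$ is real-analytic in $L^1$ and continuous in the supremum norm. The BIAWGNC is smooth. So is Rayleigh fading with known state, whose density is proportional to $e^{l/2-\theta|l|}$ with $\theta>\frac12$.

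\begin{theorem}[Smooth channels]\label{smooth}
Assume $S$ and let $(c_\theta)$ be smooth. Inside the parameter interval, the points at which $h(c_\theta)$ is not analytic can accumulate only where $B(c_\theta)\lambda'(0)\rho'(1)=1$ and $h(c_\theta)=0$.
\end{theorem}

\subsection{Decay of correlations}

Put $\sigma_i=(-1)^{X_i}$. Let $T_i$ and $T_{ij}$ be the posterior means of $\sigma_i$ and $\sigma_i\sigma_j$. The distance between two bits is the least number of checks on a path joining them. Define
\[
\kappa_{n,r}(s)=\frac1n\,\E\sum_{i,j:\ {\rm dist}(i,j)=r}(T_{ij}-T_iT_j)^2 .
\]
The overlap of $2p$ independent posterior samples is $Q_{2p}=\frac1n\sum_i\sigma_i^{(1)}\cdots\sigma_i^{(2p)}$, and $\langle-\rangle$ is the posterior average.

\begin{theorem}[Decay of correlations]\label{decay}
In the setting of theorem \ref{main}, let $I$ be a compact interval in $(0,\infty)\setminus\Theta$. There are $C<\infty$ and $\vartheta<1$ such that, for every $s\in I$,
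\begin{equation}\label{dec1}
\kappa_r(s):=\lim_n\kappa_{n,r}(s)\le C\vartheta^r,\qquad h''(s)=\frac12\sum_{r\ge0}\kappa_r(s).
\end{equation}
Moreover
\begin{equation}\label{dec2}
\lim_n\sum_{r\ge0}\int_I|\kappa_{n,r}(s)-\kappa_r(s)|\,ds=0,
\end{equation}
so that $h_n''\to h''$ in $L^1(I)$. Finally, $\E\langle(Q_{2p}-\langle Q_{2p}\rangle)^2\rangle\to0$ for every $p$ and every $s\notin\Theta$.
\end{theorem}

The quantity $\kappa_r$ sums over the whole sphere of radius $r$, so the decay beats the growth of the graph. Equation \eqref{dec2} also controls distances that grow with $n$, on average over the noise.

\subsection{Organisation of the paper}

Section \ref{s2} collects the formalism. Section \ref{s3} proves proposition \ref{replica} and identifies the local limit of the posterior. The reduction to finite dimensions, and with it theorem \ref{smooth}, is in section \ref{s4}. Section \ref{s5} establishes the spectral gap and proves theorems \ref{main} and \ref{decay}. Two lemmas are proved in the appendices.

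\section{Statistical Mechanics Formulation}\label{s2}

\subsection{Spins and observations}

Draw $\underline\sigma$ uniformly from $\{\pm1\}^n$, and observe the channel outputs together with the parity of each check. After multiplication by the true spins, the posterior has the law of the usual Gibbs measure of the code with the all-zero word sent. In this description a check is simply an observation, which may be deleted or replaced.

Suppose the observations include $Y_i=\sqrt{s_i}\,\sigma_i+Z_i$, with independent standard Gaussian $Z_i$. Whatever the other observations are, the conditional entropy $\HH$ of $\underline\sigma$ satisfies the GEXIT and correlation formulas (see \cite{RU,KM})
\begin{equation}\label{der}
\frac{\partial \HH}{\partial s_i}=-\frac12\E[1-T_i^2],\qquad
\frac{\partial^2\HH}{\partial s_i\partial s_j}=\frac12\E(T_{ij}-T_iT_j)^2 .
\end{equation}
When all $s_i=s$, it follows that $\HH/n$ is convex and $\frac12$-Lipschitz in $s$, and that
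\begin{equation}\label{budget}
\int_0^\infty\sum_{i,j}\E(T_{ij}-T_iT_j)^2\,ds\le n .
\end{equation}
Under Gaussian noise, one and two point functions control joint marginals. The following is proved in appendix \ref{appA}. Throughout, $\|\cdot\|$ is the total variation norm.

\begin{lemma}\label{gauss}
Let $A$ be a set of at most $m$ spins, and let $s$ lie in a compact interval $I\subset(0,\infty)$. Let the observation $\OO$ be a function of an observation $\OO'$. Let $Y_A=\sqrt s\,\sigma_A+Z_A$ be Gaussian observations of these spins, with $Z_A$ independent of $(\underline\sigma,\OO')$. Denote by $\mu,\mu'$ the joint posteriors of the spins in $A$ given $(\OO,Y_A)$ and $(\OO',Y_A)$, and by $T,T'$ their moments. For each $\varepsilon>0$ there is $C=C(\varepsilon,m,I)$ such that
\begin{align}
\E\|\mu-\mu'\|&\le\varepsilon+C\sum_{i\in A}\E(T_i-T_i')^2,\label{ga}\\
\E\|\mu-\otimes_{i\in A}\mu_i\|&\le\varepsilon+C\sum_{i\ne j\in A}\E(T_{ij}-T_iT_j)^2 .\label{gb}
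\end{align}
\end{lemma}

\subsection{Densities}

A density is a probability measure on $(-\infty,+\infty]$ with $x(-dl)=e^{-l}x(dl)$. Equivalently, it is an arbitrary law on $[0,1]$ for $t=|\tanh(l/2)|$. We use the following standard facts \cite{RU,KYMP}.

The set $\X$ is compact and metrizable in the weak topology, and $\vc,\cc,H,B$ are continuous. Put $q_p(x)=\int t^{2p}dx$ and $\gamma_p=1/(2p(2p-1))$ for $p\ge1$. Then $\sum_p\gamma_p=\ln2$, the $q_p$ determine $x$, and
\begin{gather}
H(x)=\ln2-\sum_p\gamma_pq_p(x),\qquad q_p(x\cc y)=q_p(x)q_p(y),\label{mom}\\
H(x\vc y)+H(x\cc y)=H(x)+H(y).\label{dual}
\end{gather}
The parameter $B(x)=\int\sqrt{1-t^2}\,dx$ is multiplicative under $\vc$ and subadditive under $\cc$. Hence
\begin{equation}\label{bhat}
B(F_c(x))\le B(c)\,\lambda(\rho'(1)B(x)).
\end{equation}

Both convolutions extend to bounded bilinear maps on signed densities, so $F_c$ and $\Phi$ are polynomials in $x$. Let $E$ be the Banach space of signed densities of mass zero. Let $K\subset E$ be the closed cone of those $\delta$ with $\int\varphi(t)\,d\delta\ge0$ for every continuous convex nondecreasing $\varphi$. Then $x$ is degraded with respect to $x'$, written $x\preceq x'$, exactly when $x'-x\in K$. Either convolution with a positive measure preserves $K$. With $u=\Delta_\infty-\Delta_0$ we have
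\begin{equation}\label{unit}
\|\delta\|u\pm\delta\in K\qquad\text{for all }\delta\in E,
\end{equation}
because $|\int\varphi\,d\delta|\le\|\delta\|(\varphi(1)-\varphi(0))$.

Put $\psi_k(q)=q^k-1+kq^{k-1}(1-q)$. By \eqref{mom},
\begin{equation}\label{Phi2}
\Phi(c,x)=H(c\vc\Lambda(\rho(x)))+\alpha\sum_kP_k\sum_p\gamma_p\psi_k(q_p(x)).
\end{equation}
For $z\in\X$ and $\delta\in E$, \eqref{dual} gives $H(z\vc\delta)=\sum_p\gamma_p(q_p(z)-1)q_p(\delta)$. Differentiating \eqref{Phi2} in $x$ therefore gives the gradient formula of \cite{KYMP},
\begin{equation}\label{grad}
D\Phi(c,x)\,\delta=(F_c(x)-x,\delta)_x ,
\end{equation}
where
\[
(\delta,\delta')_x=\Lambda'(1)\sum_p\gamma_p\,\rho'(q_p(x))\,q_p(\delta)q_p(\delta').
\]
This form is bounded on $E$. It is positive definite when $x\ne\Delta_0$.

\begin{lemma}\label{fixed}
Every $x\in\M(c)$ is a fixed point of $F_c$.
\end{lemma}

\begin{proof}
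If $x\neq\Delta_0$, use the admissible direction $F_c(x)-x$ in \eqref{grad}. If $x=c=\Delta_0$, then $x$ is fixed. If $c\ne\Delta_0$, the derivative of $\Phi$ along $\Delta_0+\tau u$ is at least $\Lambda'(1)\rho'(\tau)(\ln2-H(c)-\tau\ln2)$. This is positive for small $\tau>0$, so $\Delta_0\notin\M(c)$.
\end{proof}

\section{The Interpolation and Cavity Methods}\label{s3}

In this section each spin is observed through $\tilde c=c\vc c_s$, where $c$ is any BMS channel. Fix $x\in\X$ and a small $\eta>0$. To \emph{split} a check of degree $k$ means to replace its parity by $k$ independent observations, one per socket, through the channel $x^{\cc(k-1)}$. A \emph{partial graph} has $O(n)$ variable nodes and a list of checks, possibly split, attached uniformly at random so that at least $\eta n$ variable sockets remain free.

Given a partial graph and its observations, let $V\in\X$ be the empirical law of $|T_i|$ over the free sockets. Write $\bar o(1)$ for a function of $s$ whose $L^1$ norm on each compact subinterval of $(0,\infty)$ vanishes as $n\to\infty$, with $\eta$ fixed.

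Choose a bounded number of free sockets uniformly. Any given pair of variables is hit with probability $O(n^{-2})$. By \eqref{budget} and \eqref{gb} we obtain:

\begin{quote}
$(\ast)$ Up to an expected total variation error $\bar o(1)$, the chosen sockets lie on distinct variables, their joint posterior is a product measure, and their values $|T_i|$ are independent samples from $V$.
\end{quote}

The error is uniform over the list of checks. The change of entropy caused by attaching a bounded structure to these sockets is a uniformly continuous function of their joint posterior. We may therefore compute it from $(\ast)$.

\subsection{Proof of proposition \ref{replica}}

\noindent{\bf Lower bound.} Up to $\bar o(1)$, attaching a check of degree $k$ lowers the mean entropy by $\E H(V^{\cc k})$. By \eqref{dual}, attaching a split check lowers it by $k\,\E[H(V\cc x^{\cc(k-1)})-H(x^{\cc(k-1)})]$. The entropy with the check, minus the entropy with the split check, is thus
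\[
\sum_p\gamma_p\psi_k(q_p(x))+\E R_k(V,x)+\bar o(1),
\]
where
\[
R_k(V,x)=\sum_p\gamma_p\bigl[q_p(V)^k-q_p(x)^k-kq_p(x)^{k-1}(q_p(V)-q_p(x))\bigr].
\]
This remainder is continuous and nonnegative, and vanishes only for $V=x$.

Start from a graph $G$ of the ensemble, delete its first $\lceil\eta n\rceil$ checks, and split the others one by one. Let $G_j$ be the partial graph in which $j$ checks have been split and the next one, of degree $k_j$, has been removed. Let $V_j$ be its empirical law. At the end the spins are independent, with entropy per bit $H(\tilde c\vc\Lambda(\rho(x)))+O(\eta)+o(1)$. Summing the increments and using \eqref{Phi2} gives the sum rule
\begin{equation}\label{sum}
h_n(\tilde c)=\Phi(\tilde c,x)+\frac1n\sum_j\E R_{k_j}(V_j,x)+O(\eta)+\bar o(1).
\end{equation}

\noindent{\bf Upper bound.} Let $\HH(N,M)$ be the mean entropy with $N_d$ variables of degree $d$ and $M_k$ unsplit checks of degree $k$. Set it to zero if there are too few variable sockets. Take $N_d,M_k$ independent and Poisson, with means $n\Lambda_d$ and $n(1-\eta)\alpha P_k$, where $n$ is now real. Then
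\begin{align*}
\frac{d}{dn}\E\HH={}&\sum_d\Lambda_d\,\E[\HH(N+e_d,M)-\HH(N,M)]\\
&+(1-\eta)\alpha\sum_kP_k\,\E[\HH(N,M+e_k)-\HH(N,M)].
\end{align*}
The graph is partial except with exponentially small probability. By $(\ast)$ the second line equals $-\alpha\E H(P(V))+O(\eta)+\bar o(1)$.

For the first line, remove the extra variable and its neighbouring checks. Asymptotically its sockets behave independently: each is free with probability $\eta$, and otherwise leads to a separate check, of degree $k$ with probability $kP_k/P'(1)$. Let $k_1,\dots,k_m$ be these degrees, and put $J=\sum_ie_{k_i}$ and $y_i=V^{\cc(k_i-1)}$. What remains is a uniform graph with counts $(N,M-J)$. These counts have the law of $(N,M)$ up to $o(1)$ in total variation.

By $(\ast)$ and the chain rule, restoring the variable and its checks changes the entropy by
\[
H(\tilde c\vc y_1\vc\cdots\vc y_m)-\sum_iH(y_i).
\]
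Passing instead from $(N,M-J)$ to $(N,M)$ changes it by $-\sum_iH(V\cc y_i)$. Subtracting, averaging and comparing with \eqref{Phi}, we find
\[
\frac{d}{dn}\E\HH=\E\,\Phi(\tilde c,V)+O(\eta)+\bar o(1)\le h(\tilde c)+O(\eta)+\bar o(1).
\]
The same couplings show that changing one count, between feasible values, changes $\HH$ by $O(1)$. Hence $\E\HH/n=h_n(\tilde c)+O(\eta)+o(1)$. Integration in $n$ gives $h_n(\tilde c)\le h(\tilde c)+O(\eta)+\bar o(1)$.

Average both bounds over a short interval of values of $s$, let $n\to\infty$, and then let $\eta\to0$. Since $h_n$, $h$ and $\Phi$ are $\frac12$-Lipschitz in $s$, shrinking the interval proves convergence at every $s\ge0$. The case $s=0$ is the proposition.\qed

\subsection{The local limit of the posterior}

Now take $\tilde c=c_s$. The \emph{tree model} of depth $r\ge1$ is the usual random neighbourhood tree of a variable node, cut at the variables of depth $r$. These leaves are observed through $x$ and all other variables through $c_s$.

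\begin{proposition}\label{local}
If $h$ is differentiable at $s>0$, then $\M(s)$ is a single density $x$. For each $r$, the ball of radius $r$ around a uniform variable, together with the Gibbs marginal on it, converges in law to the tree model. In particular the soft estimate at the root has limiting density $z_s=c_s\vc\Lambda(\rho(x))$, and $h'(s)=-\frac12(1-q_1(z_s))$.
\end{proposition}

\begin{proof}
Take any $x\in\M(s)$ and a small $\tau>0$. Put $\eta=\tau^2$ and let $s'$ be uniform on $[s,s+\tau^2]$. Limits below are taken first as $n\to\infty$ and then as $\tau\to0$.

For each of the finitely many possible trees, form a reduced ensemble by subtracting its checks and its non-leaf variables from the node counts. The sum rule \eqref{sum} holds for each reduced ensemble, and $h(s')-\Phi(s',x)=O(\tau^2)$. The remainders are nonnegative. Hence some $j\le\tau n$ satisfies
\[
\E R_{k_j}(V_j,x)=O(\tau)+o(1)
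\]
in all reduced ensembles at once, the expectation including $s'$. For this choice $V_j\to x$ in probability.

Consider $G_j$ in the original ensemble. With probability $1-O(\tau)-o(1)$, the ball in $G$ is a tree and none of its checks has been deleted or split. Condition on its shape, and remove its checks and its non-leaf variables. Up to $o(1)$ in total variation, we are left with $G_j$ of the reduced ensemble, and the leaves are attached at uniformly chosen free sockets. By $(\ast)$, the information on the leaves is asymptotically that of independent observations through $x$. Restoring the ball proves the asserted convergence for $G_j$ at $s'$.

To return to $G$, let $G^\circ$ be obtained from $G_j$ by deleting the split checks. Both $(G,s)$ and $(G_j,s')$ add observations to $(G^\circ,s)$. The three entropies per bit are convex in the signal-to-noise ratio, and lie within $O(\tau)+o(1)$ of $h$. Their derivatives at $s$ and $s'$ therefore tend to $h'(s)$. For either refinement, \eqref{der} and the martingale property give
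\[
\frac1n\sum_i\E(T_i-T_i^\circ)^2=\frac1n\sum_i\E[T_i^2-(T_i^\circ)^2]\longrightarrow0 .
\]
Each variable belongs to a bounded number of balls. By \eqref{ga}, the three posteriors on the ball are asymptotically equal. This proves the convergence for $(G,s)$.

It follows that $z_s$ is the same for every $x\in\M(s)$. For $0<\beta<1$,
\[
\int e^{-\beta l}dz_s=\int e^{-\beta l}dc_s\cdot\Lambda\Bigl(\int e^{-\beta l}d\rho(x)\Bigr).
\]
As $\Lambda$ is strictly increasing on $[0,\infty)$, $z_s$ determines $\rho(x)$, and hence $x=F_s(x)$. The formula for $h'$ follows from \eqref{der} and convexity.
\end{proof}

\section{Reduction to Finite Dimensions}\label{s4}

From now on we assume $S$, and channels have no mass at $l=+\infty$. Convolution with a smooth channel regularizes densities locally, but it does not keep mass from escaping to infinity. A fixed point can even have an atom $a(x)=x(\{+\infty\})$ strictly between $0$ and $1$. We first control this atom. Since $a(F_c(x))=f(a(x))$, the atom of a fixed point is one of the finitely many solutions of $f(a)=a$. Note also that $a(x)$ is weakly upper semicontinuous.

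\subsection{The mass at infinity}

\begin{lemma}\label{persist}
Let $a\in(0,1]$ satisfy $f(a)=a$ and $f'(a)<1$. Let $x_j$ be fixed points, for arbitrary channels, converging weakly to $x$ with $a(x)\ge a$. Then $a(x_j)\ge a$ for all large $j$.
\end{lemma}

\begin{proof}
Suppose a fixed point $x'$ dominates, as a measure, a positive symmetric measure $\mu$ of mass $\beta$ with $B(\mu)\le\omega$. Then $y=\rho(x')$ dominates $\nu=\rho(\mu)$, which has mass $\rho(\beta)$ and satisfies $B(\nu)\le\rho'(\beta)\omega$. So $x'$ also dominates $c\vc[\lambda(y)-\lambda(y-\nu)]$. By multiplicativity of $B$ and convexity of $\lambda$, this new measure has parameters
\[
\beta'=f(\beta),\qquad \omega'=\lambda\bigl(1-\rho(\beta)+\rho'(\beta)\omega\bigr)-\lambda\bigl(1-\rho(\beta)\bigr).
\]
This planar map fixes $(a,0)$, where its Jacobian is $f'(a)$ times the identity. Thus $(a,0)$ is attracting. By weak convergence, for large $j$ the density $x_j$ dominates a measure with parameters in the basin of attraction. Iterating, $x_j$ dominates measures whose masses tend to $a$ and whose Bhattacharyya parameters tend to $0$. Hence $a(x_j)\ge a$.
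\end{proof}

The next lemma is where optimality of the fixed point is used.

\begin{lemma}\label{atom}
If $x\in\M(c)$ and $x\neq\Delta_\infty$, then $f'(a(x))<1$.
\end{lemma}

\begin{proof}
Put $a=a(x)<1$. If the claim fails, then $f'(a)>1$ by $S$. Let $a_1\le1$ be the next solution of $f(a_1)=a_1$. Then $f$ exceeds the identity on $(a,a_1)$, and $f'(a_1)<1$ by $S$. By lemmas \ref{fixed} and \ref{persist}, the set
\[
\M_-=\{x'\in\M(c):a(x')<a_1\}
\]
is compact. It therefore has positive distance from the compact set $\X_+=\{x'\in\X:a(x')\ge a_1\}$, which contains the rest of $\M(c)$.

Let $c^\varepsilon=(1-\varepsilon)c+\varepsilon\Delta_\infty$, and define $x_0=x$ and $x_{j+1}=F_{c^\varepsilon}(x_j)$. We have $x_0\preceq x_1$, hence $x_j\preceq x_{j+1}$ for all $j$. Any $x'$ on the segment from $x_j$ to $x_{j+1}$ satisfies $x'\preceq x_{j+1}\preceq F_{c^\varepsilon}(x')$. By \eqref{grad}, $\Phi(c^\varepsilon,x_j)$ is nondecreasing in $j$. Since $|\Phi(c^\varepsilon,\cdot)-\Phi(c,\cdot)|\le\varepsilon\ln2$, we get
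\[
\Phi(c,x_j)\ge h(c)-2\varepsilon\ln2\qquad\text{for all }j .
\]
As $\varepsilon\to0$, all the $x_j$ thus approach $\M(c)$, uniformly in $j$. Points of $\M(c)$ are fixed by $F_c$, so the distance from $x_j$ to $x_{j+1}$ also tends to zero uniformly. For small $\varepsilon$ the sequence must then stay near $\M_-$, and away from $\X_+$.

On the other hand $a(x_{j+1})=\varepsilon+(1-\varepsilon)f(a(x_j))$, and this recursion has no fixed point in $[a,a_1)$. So the increasing sequence $a(x_j)$ has limit at least $a_1$. Every limit point of $(x_j)$ then lies in $\X_+$, a contradiction.
\end{proof}

The perfect fixed point is handled by the stability argument of \cite{RSU}.

\begin{lemma}\label{perfect}
Suppose $c^{(j)}\to c$ and $B(c)\lambda'(0)\rho'(1)\ne1$. If fixed points $x_j$ of $F_{c^{(j)}}$ converge to $\Delta_\infty$, then $x_j=\Delta_\infty$ for all large $j$.
\end{lemma}

\begin{proof}
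If the product is less than one, use \eqref{bhat}. Otherwise put $e(x)=\int(1-t)\,dx$. By Chernoff's theorem $e(c^{\vc r})^{1/r}\to B(c)$, so some $r$ satisfies $(\lambda'(0)\rho'(1))^re(c^{\vc r})>1$. The density $x_j$ is degraded with respect to the BEC of erasure probability $e(x_j)$. Apply $r$ iterations to both, and expand to first order at $\Delta_\infty$:
\[
e(x_j)\ge(\lambda'(0)\rho'(1))^r\,e\bigl((c^{(j)})^{\vc r}\bigr)\,e(x_j)-O\bigl(e(x_j)^2\bigr).
\]
This forces $e(x_j)=0$ for large $j$.
\end{proof}

\subsection{The linearized operator}

Let $x\in\X$ have atom $a$. Denote by $w$ the restriction of $\rho'(x)$ to finite $l$, and by $g$ the restriction of $c\vc\lambda'(\rho(x))$ to finite $l$. The atom of $\rho'(x)$ is $\rho'(a)$, and the mass of $g$ is $\lambda'(1-\rho(a))$. Since $\Delta_\infty\vc\delta=0$ on $E$,
\begin{equation}\label{split}
DF_c(x)\,\delta=\rho'(a)\,g\vc\delta+g\vc(w\cc\delta),\qquad \rho'(a)\|g\|=f'(a).
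\end{equation}
For a signed measure $\delta$ of nonzero mass, the same expression is valid on finite $l$.

\begin{lemma}\label{chart}
Let $(c_\theta)$ be smooth, and let $x_0\in\M(c_{\theta_0})$ be different from $\Delta_\infty$.
\begin{enumerate}
\item[(i)] On $E$, the operator $\LL=DF_{c_{\theta_0}}(x_0)$ is the sum of a compact operator and an operator of norm less than one.
\item[(ii)] If $\theta_j\to\theta_0$ and fixed points $x_j\in\X$ of $F_{c_{\theta_j}}$ converge weakly to $x_0$, then $\|x_j-x_0\|\to0$.
\item[(iii)] If $|\theta-\theta_0|$ and $\|x-x_0\|$ are small enough, every signed fixed point $x\in x_0+E$ of $F_{c_\theta}$ belongs to $\X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $a=a(x_0)$. Lemma \ref{atom} gives $f'(a)<1$.

(i) The first term of \eqref{split} has norm at most $f'(a)$. The output of a check node is no larger in modulus than either input. Hence, for every signed $\delta$,
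\begin{equation}\label{tight}
|w\cc\delta|(|l|>L)\le\|\delta\|\,w(|l|>L).
\end{equation}
So $\delta\mapsto w\cc\delta$ sends the unit ball to a bounded tight family of measures on $\R$. Convolution with $g\in L^1(\R)$ preserves boundedness and tightness, and makes the family uniformly continuous under translations in $L^1$. By the Kolmogorov--Riesz criterion the second term is compact.

(ii) The atoms $a(x_j)$ take finitely many values. Upper semicontinuity and lemma \ref{persist} give $a(x_j)=a$ for large $j$. The finite parts of $\lambda(\rho(x_j))$ then have the same mass as the finite part of their limit, so they converge weakly as measures on $\R$. After convolution with $c_{\theta_0}$ their densities converge pointwise, and hence in $L^1$ by Scheff\'e's lemma. Finally, $\|c_{\theta_j}-c_{\theta_0}\|\to0$.

(iii) The identity $a(x)=f(a(x))$ holds for signed fixed points of mass one. As the root $a$ is isolated, $a(x)=a\ge0$. The fixed point equation shows that the density of $x$ on $\R$ is uniformly close to that of $x_0$, which is continuous and strictly positive. Write $x=x^+-x^-$ for the Jordan decomposition and put $m=\|x^-\|$. Given $L$, in a small enough neighbourhood $x^-$ is carried by a set $A\subset\{L<|l|<\infty\}$ with $x(A)=-m$.

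Since $F=F_{c_\theta}$ is a polynomial map,
\[
x=F(x^+)-DF(x^+)\,x^-+O(m^2),\qquad F(x^+)\ge0 .
\]
Evaluate this on $A$. The measure $x^+$ is close to $x_0$ in norm, so \eqref{split} and \eqref{tight} give
\[
m\le\bigl(f'(a)+\varepsilon(L)+o(1)\bigr)m .
\]
Here $\varepsilon(L)\to0$ as $L\to\infty$, and $o(1)$ vanishes as the neighbourhood shrinks. Choose $L$ large and then the neighbourhood small. It follows that $m=0$.
\end{proof}

\subsection{Proof of theorem \ref{smooth}}

We use the following consequence of Gabrielov's theorem \cite{vdD,vdDM}. Suppose a real function on a compact interval is defined by a first order formula over the ordered real field, using finitely many real-analytic functions restricted to compact boxes. Then it is analytic outside a finite set.

Fix $\theta_0$ at which the two exceptional equalities of the theorem do not both hold. Let $x_0\in\M(c_{\theta_0})$ with $x_0\ne\Delta_\infty$. By lemma \ref{chart}(i), $1-\LL$ is a Fredholm operator. Write $E=E_0\oplus E_1$, where $E_0$ is its finite dimensional kernel, and let $\Pi$ be a bounded projection onto its range.

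We perform a Lyapunov--Schmidt reduction. By the analytic implicit function theorem, the solutions near $(\theta_0,x_0)$ of $\Pi(F_{c_\theta}(x)-x)=0$ are
\[
x(\theta,\xi)=x_0+\xi+\chi(\theta,\xi),\qquad \xi\in E_0,
\]
with $\chi$ analytic and $E_1$-valued. The remaining condition
\begin{equation}\label{red}
(1-\Pi)\bigl(F_{c_\theta}(x(\theta,\xi))-x(\theta,\xi)\bigr)=0
\end{equation}
is a finite system of analytic equations in finitely many variables. Restrict $(\theta,\xi)$ to a small compact box, which we call a chart. By lemma \ref{chart}(iii), each solution of \eqref{red} in the chart is a true density. By lemma \ref{chart}(ii), the chart contains all fixed points in a \emph{weak} neighbourhood of $(\theta_0,x_0)$.

If $\Delta_\infty\in\M(c_{\theta_0})$, then $h(c_{\theta_0})=0$, and lemma \ref{perfect} applies. The single point $\Delta_\infty$ then serves as a chart.

The set $\M(c_{\theta_0})$ is weakly compact, so finitely many of these neighbourhoods cover it. By continuity of $\Phi$ and compactness of $\X$, they also cover $\M(c_\theta)$ for $\theta$ near $\theta_0$. For such $\theta$, $h(c_\theta)$ is the maximum of the analytic functions $\Phi(c_\theta,x(\theta,\xi))$ over the solutions of \eqref{red} in finitely many charts. This is a first order definition of the required kind. Hence a neighbourhood of $\theta_0$ contains only finitely many non-analytic points.\qed

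\section{Spectral Gap and Correlations}\label{s5}

We return to the BIAWGNC. In the stability limited case we exclude $s=s_*$.

\begin{proposition}[Spectral gap]\label{gap}
Let $s>0$, and suppose $h(s+\tau)+h(s-\tau)-2h(s)\le C\tau^2$ for all small $\tau$. Then the maximizer $x$ is unique. Either $x=\Delta_\infty$, or $\LL=DF_s(x)$ has spectral radius less than one on $E$. Near $s$ the maximizer stays unique, and both it and $h$ are analytic.
\end{proposition}

\begin{proof}
The convex function $h$ is differentiable at $s$, so $x$ is unique by proposition \ref{local}. Maximizers at nearby parameters converge weakly to $x$. If $x=\Delta_\infty$, lemma \ref{perfect} finishes the proof. Assume $x\neq\Delta_\infty$.

Put $b=\partial_sF_s(x)$. It lies in $K$, since the Gaussian channels are ordered by degradation. Under continuous Gaussian observation the posterior mean of a spin obeys $dT=(1-T^2)\,dW$. As $x$ has a positive density on $\R$, It\^o's formula gives
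\begin{equation}\label{bpos}
q_p(b)=p(2p-1)\int t^{2p-2}(1-t^2)^2\,dx>0\qquad(p\ge1).
\end{equation}
Abbreviate $(\cdot,\cdot)_x$ to $(\cdot,\cdot)$. At the fixed point, \eqref{grad} yields
\begin{equation}\label{hess}
D\Phi=0,\qquad \partial_sD\Phi\,\delta=(b,\delta),\qquad D^2\Phi(\delta,\delta')=((\LL-1)\delta,\delta').
\end{equation}
In particular $\LL$ is symmetric for this form. It also preserves $K$.

We test the variational formula on the densities $x^\tau=F_{s+\tau}^{\,r}(x)$, where $r$ is a fixed number of iterations. Their velocity at $\tau=0$ is $v=\sum_{j<r}\LL^jb$. The function $\Phi(s+\tau,x^\tau)$ lies below $h(s+\tau)$ and touches it at $\tau=0$. So its second derivative there is at most $C$. Using \eqref{hess} and $(\LL-1)v=\LL^rb-b$, we get
\[
C\ge\partial_s^2\Phi+2(b,v)+((\LL-1)v,v)=\partial_s^2\Phi+\sum_{j<2r}(b,\LL^jb).
\]
All terms of the sum are nonnegative, and $r$ is arbitrary. Therefore $(\LL^jb,\LL^jb)=(b,\LL^{2j}b)\to0$. By symmetry and Cauchy--Schwarz,
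\[
(b,\LL^ju)=(\LL^jb,u)\longrightarrow0 .
\]
Since $\LL^ju\in K$, \eqref{bpos} now shows that $q_p(\LL^ju)\to0$ for every $p$. By \eqref{unit},
\[
|q_p(\LL^j\delta)|\le\|\delta\|\,q_p(\LL^ju)\longrightarrow0\qquad\text{for every }\delta\in E .
\]
The moments separate $E$, so $\LL$ has no complex eigenvalue of modulus at least one. By lemma \ref{chart}(i), any spectral value of such modulus would be an eigenvalue. The spectral radius is thus less than one.

The implicit function theorem gives an analytic branch of fixed points through $(s,x)$, locally unique in norm. By lemma \ref{chart}(ii), all maximizers at nearby parameters lie on this branch.
\end{proof}

The Gaussian density degenerates at $s=0$, so this end of the range needs a separate argument. It is given in appendix \ref{appB}.

\begin{lemma}\label{high}
There is $s_0>0$ such that $h'$ exists and is locally Lipschitz on $(0,s_0)$.
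\end{lemma}

\begin{proof}[Proof of theorem \ref{main}]
Let $\Theta$ be the set of non-analytic points of $h$, with $s_*$ added in the stability limited case. For large $s$, \eqref{bhat} leaves $\Delta_\infty$ as the only fixed point, so $h=0$. For small $s$, $h$ is analytic by lemma \ref{high} and proposition \ref{gap}. On the remaining compact interval theorem \ref{smooth} applies, with $B(c_s)=e^{-s/2}$. This proves (a).

Outside $\Theta$ the hypothesis of proposition \ref{gap} holds. By proposition \ref{local}, the bit error probability tends to $\frac12\int(1-t)\,dz_s$. This gives (b) and (c). If $h'$ is continuous at a point of $\Theta\setminus\{s_*\}$ and $h''$ is bounded nearby, then proposition \ref{gap} makes $h$ analytic there. This contradiction proves (d).
\end{proof}

\begin{proof}[Proof of theorem \ref{decay}]
By proposition \ref{local}, $\kappa_{n,r}(s)$ converges to the expected sum $\kappa_r(s)$ of squared correlations between the root and level $r$ in the tree model of depth $r+1$. If $x_s=\Delta_\infty$, these sums vanish and $h=0$ near $s$, so \eqref{dec1} is clear. Assume otherwise.

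For $r\ge1$, raise the signal-to-noise ratio by $\tau$ at level $r$ only. The density of messages leaving that level changes with velocity $b$. The density of messages leaving level one therefore changes with velocity $\LL^{r-1}b$. When the latter density is $x'$, the root satisfies $-\frac12\E[1-T^2]=\partial_s\Phi(s,x')$. Differentiate in $\tau$ and compare \eqref{der} with \eqref{hess}. Together with the diagonal case of \eqref{der}, this gives
\[
\tfrac12\kappa_0=\partial_s^2\Phi,\qquad \tfrac12\kappa_r=(b,\LL^{r-1}b)\quad(r\ge1).
\]
The operator $\LL$ is norm continuous in $s$ and has spectral radius less than one. Hence $\|\LL^r\|\le C\vartheta^r$ uniformly on $I$. Also $h'(s)=\partial_s\Phi(s,x_s)$ and $\frac{d}{ds}x_s=\sum_j\LL^jb$. These facts prove \eqref{dec1}.

By convexity $h_n'\to h'$ at the endpoints of $I$. With \eqref{der} and \eqref{dec1} this gives
\[
\sum_r\int_I\kappa_{n,r}\,ds=2\int_Ih_n''\,ds\longrightarrow2\int_Ih''\,ds=\sum_r\int_I\kappa_r\,ds .
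\]
The integrands are nonnegative and converge pointwise in $(r,s)$. Scheff\'e's lemma gives \eqref{dec2}.

The mean posterior variance of $Q_{2p}$ is at most $2p\,n^{-2}\sum_{i,j}\E|T_{ij}-T_iT_j|$. Condition on a better observation at $s'>s$. The law of total covariance, Cauchy--Schwarz and \eqref{der} give
\[
\frac1{n^2}\sum_{i,j}\E|T_{ij}-T_iT_j|\le\sqrt{2h_n''(s')/n}+2\bigl(h_n'(s')-h_n'(s)\bigr).
\]
Average over $s'\in[s,s+\tau]$ and let $n\to\infty$. The first term vanishes by \eqref{budget}. The second then vanishes as $\tau\to0$, since $h'$ is continuous at $s$.
\end{proof}

\section{Conclusion}

Near its optimal fixed points, density evolution on a smooth channel is equivalent to a finite system of analytic equations. This gives the phase diagram of MAP decoding the same finite structure as on the BEC. On the Gaussian channel, the spectral gap of the linearized equation also controls the codebit correlations.

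Three questions remain open. We have not excluded an accumulation of transitions at $s_*$ for stability limited ensembles, nor treated the ensembles that violate $S$. The binary symmetric channel is not covered, since it provides no smoothing for lemma \ref{chart}. Finally, at distances that grow with $n$, the estimate \eqref{dec2} is averaged over the noise. A pointwise version would show that $h_n''(s)$ converges at every $s\notin\Theta$.

\appendix

\section{Proof of lemma \ref{gauss}}\label{appA}

Condition on $\OO'$. Let $\nu,\nu'$ be the joint posteriors of the spins in $A$ given $\OO$ and $\OO'$. Then $Y_A$ has a strictly positive Gaussian mixture density determined by $\nu'$ and $s$. Put $\Gamma_\nu(v)=\ln\sum_\sigma\nu(\sigma)e^{v\cdot\sigma}$. The means and covariances of $\mu$ are the gradient and Hessian of $\Gamma_\nu$ at $\sqrt s\,Y_A$, and likewise for $\mu'$. The conditional expectations of all terms in \eqref{ga} and \eqref{gb} are continuous functions of $(\nu,\nu',s)$, which ranges over a compact set.

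If the conditional version of the sum in \eqref{ga} is zero, then $\nabla\Gamma_\nu=\nabla\Gamma_{\nu'}$ everywhere, so $\nu=\nu'$. If that of the sum in \eqref{gb} is zero, all mixed second derivatives of $\Gamma_\nu$ vanish, so $\nu$ is a product measure. In each case the left side is zero. By compactness, the sum is bounded away from zero on the set where the left side is at least $\varepsilon$. This gives both inequalities conditionally on $\OO'$, and we average.\qed

\section{Proof of lemma \ref{high}}\label{appB}

Let $s$ range over the points of differentiability of $h$, so that $x_s$ and $z_s$ are given by proposition \ref{local}. Put $m_0=1+2h'(0+)=\lim_{s\to0}q_1(z_s)$.

\medskip
\noindent{\bf The limit as $s\to0$.} The channel $c_s$ is degraded with respect to the erasure channel that reveals a spin with probability $\sqrt s$. Hence $\frac1n\sum_i\E|T_i|$ is at most the mean fraction $\phi_n$ of spins determined under that erasure channel. Let $\tilde h_n(s')$ be the entropy per bit given both this erasure channel and $c_{s'}$. At $s'=0$ the posterior means lie in $\{0,\pm1\}$. By \eqref{der} and convexity,
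\[
\phi_n=1+2\tilde h_n'(0)\le1+\frac{2}{s'}\bigl(h_n(s')-h_n(0)+\sqrt s\bigr).
\]
Let $n\to\infty$, then $s\to0$, then $s'\to0$. We obtain $\limsup_{s\to0}\int t\,dz_s\le m_0$.

Any limit point $x_0$ of $x_s$ belongs to $\M(\Delta_0)$. The density $z_0=\Lambda(\rho(x_0))$ satisfies $\int t\,dz_0\le\int t^2dz_0$, so it is carried by $l\in\{0,\infty\}$. The same must then hold for $\rho(x_0)$, and for $x_0=\lambda(\rho(x_0))$. Thus
\[
x_0=a\Delta_\infty+(1-a)\Delta_0,\qquad 1-\Lambda(1-\rho(a))=m_0 .
\]
The last equation determines $a$, so $x_s\to x_0$. If $a=1$, then $h'(0+)=0$ and $h$ is constant. Otherwise $f'(a)<1$ by lemma \ref{atom}. As in lemma \ref{chart}(ii), $a(x_s)=a$ for small $s$.

\medskip
\noindent{\bf A contraction.} For any $\zeta>0$, the density $x_s$ therefore lies, for small $s$, in the convex set
\[
U=\Bigl\{x\in\X:\ a(x)=a,\ \int_{t<1}t\,dx\le\zeta\Bigr\}.
\]
Let $\varphi$ be continuous, convex and nondecreasing, with $\varphi(0)=0$ and $\varphi(1)=1$. Then $0\le\varphi(t)\le t$, and $w\cc u=w-\|w\|\Delta_0$. For $x\in U$, \eqref{split} gives
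\[
\int\varphi\,d\bigl(DF_s(x)u\bigr)\le f'(a)+\int t\,d(g\vc w).
\]
As $\zeta,s\to0$, both $g$ and $w$ concentrate at $l=0$, uniformly on $U$. So the right side is at most some $\vartheta<1$ when $\zeta$ and $s$ are small. This says that $\vartheta u-DF_s(x)u\in K$.

Define $\|\delta\|_*=\inf\{C\ge0:Cu\pm\delta\in K\}$, which is at most $\|\delta\|$ by \eqref{unit}. Since $DF_s(x)$ preserves $K$, it has norm at most $\vartheta$ for $\|\cdot\|_*$. Integrating along a segment in $U$, we get for small $s$ and $s'$
\[
(1-\vartheta)\|x_s-x_{s'}\|_*\le\|c_s-c_{s'}\| .
\]
The derivative of $x\mapsto q_1(c_s\vc\Lambda(\rho(x)))$ is nonnegative on $K$ and uniformly bounded at $u$. This map is therefore Lipschitz for $\|\cdot\|_*$. Hence $h'(s)=-\frac12(1-q_1(z_s))$ is Lipschitz on the differentiability points of each compact subinterval of some $(0,s_0)$. These points are dense and $h$ is convex, so the lemma follows.\qed

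\end{document}
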